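\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\myparagraph}[1]{\par\smallskip\noindent\textbf{#1.}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dn}{^{\downarrow}}
\newcommand{\up}{^{\uparrow}}

\title{On the Cost of Reversibility for Two-Way Transducers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reversible two-way transducers can be composed at polynomial cost, so it matters how cheaply other transducers can be brought into this form.
Dartois, Fournier, Jecker and Lhote uniformized every non-deterministic two-way transducer with $n$ states by a reversible one with $2^{O(n^2)}$ states, and conjectured that polynomially many states suffice in the deterministic case.
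We prove their conjecture, with $O(n^6)$ states.
It follows that deterministic two-way transducers can be composed with a polynomial blow-up.

For non-deterministic transducers, we lower the cost of uniformization to $2^{O(n\log^2 n)}$.
In view of a recent $2^{\Omega(n)}$ lower bound, the exponent is optimal up to the factor $\log^2 n$.
The same bound holds for turning a non-deterministic two-way automaton into a deterministic one.
\end{abstract}

\section{Introduction}

\myparagraph{Two-way transducers}
A two-way transducer is a finite automaton whose head moves in both directions and whose transitions write on an output tape.
The deterministic ones compute the regular functions, which are also the string functions definable in monadic second-order logic~\cite{EH01}.
This class is closed under composition.
Composing two given machines is nevertheless difficult, because the second one may move left on a word that the first one only produces from left to right.

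\myparagraph{Reversible transducers}
Dartois, Fournier, Jecker and Lhote~\cite{DFJL17} observed that the difficulty disappears for \emph{reversible} transducers, in which a configuration has at most one successor and at most one predecessor.
Two such machines compose by a product construction.
They made deterministic transducers reversible at quadratic cost in the one-way case and at exponential cost in the two-way case, and conjectured that the latter cost is in fact polynomial.
Our first result confirms this: $O(n^6)$ states are enough.
Polynomial composition therefore holds for all deterministic two-way transducers.

\myparagraph{Uniformization and determinization}
To uniformize a relation is to select one output for each input in its domain.
The main theorem of~\cite{DFJL17} uniformizes a non-deterministic two-way transducer with $n$ states by a reversible one with $2^{O(n^2)}$ states.
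The exponent comes from tables that record the behavior of the machine on a suffix of the input.
Our second result avoids these tables and reaches $2^{O(n\log^2 n)}$ states.
Forgetting the outputs, it gives the same upper bound for the problem of Sakoda and Sipser~\cite{SS78}, the conversion of non-deterministic two-way automata into deterministic two-way automata.
We do not reach $2^{O(n)}$, which would match the lower bound.

\myparagraph{Related work}
Uniformization of two-way transducers was first obtained by de Souza~\cite{dS13}.
Since~\cite{DFJL17}, reversible transducers with $2^{O(n)}$ states have been built from non-deterministic one-way transducers~\cite{DGGK22}, and with $2^{O(n\log n)}$ states from deterministic two-way transducers, also over infinite words for a fixed number of colors and acceptance conditions~\cite{DGGGK24}.
For the problem of Sakoda and Sipser, the best earlier upper bound known to us is $2^{O(n^2)}$, through one-way automata~\cite{She59,Kap06}.
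A $2^{\Omega(n)}$ lower bound over growing alphabets appears in a recent preprint of OpenAI~\cite{OAI26}.

We reuse several ideas.
Touring the tree of configurations goes back to Sipser~\cite{Sip80}, and was used for reversibility in~\cite{LMT00,KO13}.
The lower bound of~\cite{OAI26} also treats such tours as products of matchings.
Two synchronized heads are used to find a position again in~\cite{HU67} and in the tree-outline construction of~\cite{DFJL17}.
Undoing a computation to erase its traces is due to Bennett~\cite{Ben73}.
Our potentials are chains of the closed sets with which Vardi~\cite{Var89} certifies rejection, and our nested blocks are in the spirit of Simon's factorization forests~\cite{Sim90}.

\myparagraph{Organization of the paper}
Section~\ref{sec:prelim} fixes the model.
Section~\ref{sec:results} states the results and reduces them to two constructions, which occupy Sections~\ref{sec:corners} and~\ref{sec:corridors}.
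Section~\ref{sec:concl} lists what remains open.
Two lemmas of Section~\ref{sec:corridors} are proved in the appendix.

\section{Automata and transducers}\label{sec:prelim}

\myparagraph{Transducers}
We use the model of~\cite{DFJL17}.
A \emph{two-way transducer} has a finite set $Q$ of states, each either \emph{forward} or \emph{backward}, a forward initial state $q_I$ and a forward final state $q_F$.
Each of its transitions $(p,a,q)$ carries an output word.
An input $u$ is presented between endmarkers, as $a_1\cdots a_L={\vdash}u{\dashv}$.
Its \emph{positions} are $0,\dots,L$, and $a_i$ lies between $i-1$ and $i$.

The \emph{configuration graph} has the vertices $(i,q)$.
A transition $(p,a_i,q)$ gives an edge that \emph{belongs to} the letter $a_i$.
This edge starts in $(i-1,p)$ if $p$ is forward and in $(i,p)$ otherwise.
It ends in $(i,q)$ if $q$ is forward and in $(i-1,q)$ otherwise.
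An \emph{accepting run} is a walk from $(0,q_I)$ to $(L,q_F)$, and the transducer relates $u$ to the outputs of its accepting runs.
An \emph{automaton} is a transducer without outputs.

A transducer is \emph{deterministic} if $p$ and $a$ determine $q$, and \emph{reversible} if moreover $a$ and $q$ determine $p$.
A deterministic transducer \emph{uniformizes} $\T$ if its function has the same domain as the relation of $\T$ and is contained in it.
All our bounds are independent of the alphabets.

\myparagraph{Procedures}
Two conveniences cost no states.
A transition may be split into steps that pass through \emph{auxiliary nodes} attached to the letter being read.
Also, each letter, endmarkers included, may be replaced by a fixed nonempty word.
In both cases one contracts the walks inside a letter, which preserves determinism and reversibility.
In particular, a deterministic procedure with one head and $b$ bits of memory is a transducer with $O(2^b)$ states.

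\myparagraph{Computing in small space}
Suppose that the edges of a graph with $N$ vertices, or the entries of an $N\times N$ matrix, are given by a subroutine.
With $O(\log^2N)$ bits, plus the memory for one call at a time, one can decide reachability and list the edges of a connecting walk in order~\cite{Sav70}.
Within the same bound one can compute the determinant modulo~$2$~\cite{Ber84,Bor77}.

\section{Results on reversible transducers}\label{sec:results}

\subsection{Deterministic transducers}

\begin{theorem}\label{thm:det}
From a deterministic two-way transducer with $n$ states, one can construct an equivalent reversible transducer with $O(n^6)$ states.
\end{theorem}

Call a transducer \emph{elementary} if it has the following form.
Its only transitions on the endmarkers are $(q_I,\vdash,q_I)$ and $(q_F,\dashv,q_F)$, without output.
Each other letter is of one of two kinds.
A letter $[p\to q]$, with $p\neq q$, sends $p$ to $q$ with some output.
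A letter $[p\to\bot]$ has no transition from $p$.
Both send every state other than $p$ to itself, without output.
An input is \emph{clean} if it ends with the letters $[p\to\bot]$ for all $p\neq q_F$.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Add a copy $q'$ of each state $q$, with the same direction.
Replace each letter $a$, endmarkers included, by three consecutive groups of letters:
\begin{itemize}
\item $[q'\to q]$ for all backward $q\in Q$;
\item for each $p\in Q$, the letter $[p\to q']$ with the output of $(p,a,q)$ if there is such a transition, and $[p\to\bot]$ otherwise;
\item $[q'\to q]$ for all forward $q\in Q$.
\end{itemize}
A head entering this word in state $p\in Q$ travels to the letter for $p$, becomes $q'$ there, and becomes $q$ on its way out.
So the word simulates $a$.
Finally, append the letters that make the input clean, and add new endmarkers.
We obtain an elementary transducer with $2n$ states.
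Apply Lemma~\ref{lem:elem} to it, and contract the replacement of each letter.
\end{proof}

By~\cite[Theorem~1]{DFJL17}, the composition of reversible transducers with $n_1$ and $n_2$ states is realized by a reversible transducer with $n_1n_2$ states.

\begin{corollary}
The composition of deterministic two-way transducers with $n_1$ and $n_2$ states is realized by a reversible transducer with $O(n_1^6n_2^6)$ states.
\end{corollary}

\subsection{Non-deterministic transducers}

\begin{theorem}\label{thm:unif}
From a two-way transducer with $n$ states, one can construct a reversible transducer with $2^{O(n\log^2n)}$ states that uniformizes it.
\end{theorem}

\begin{proof}
Modify the configuration graph as follows.
Add vertices $(i,\star)$, and edges without output from $(i,\star)$ to $(i-1,\star)$ for $0<i<L$.
Redirect the edges entering $(L,q_F)$ to $(L-1,\star)$, and delete all other edges that touch position $L$.
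Accepting runs now correspond to walks from $(0,q_I)$ to $(0,\star)$ with the same outputs.
Lemma~\ref{lem:path}, for width $n+1$, gives a deterministic transducer with $2^{O(n\log^2n)}$ states that writes the output of such a walk whenever there is one.
Theorem~\ref{thm:det} makes it reversible.
\end{proof}

\begin{corollary}
Every two-way automaton with $n$ states is equivalent to a deterministic, and even reversible, two-way automaton with $2^{O(n\log^2n)}$ states.
\end{corollary}

For comparison, \cite{OAI26} gives for each $h\geq2$ a non-deterministic automaton with $h+3$ states such that every equivalent deterministic two-way automaton with $s$ states satisfies $4(s+2)^2\geq2^{\lfloor(h-2)/31\rfloor}$.
A uniformizer recognizes the domain of the relation, so the bound in Theorem~\ref{thm:unif} cannot be lowered to $2^{o(n)}$.
None of our proofs depends on that preprint.

\section{The three-corner construction}\label{sec:corners}

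\begin{lemma}\label{lem:elem}
From an elementary transducer $\T$ with $n$ states, one can construct a reversible transducer with $O(n^6)$ states that agrees with $\T$ on all clean inputs.
\end{lemma}

The only obstacle to reversibility is a \emph{merge}, that is, an occurrence of a letter $[p\to q]$, where two configurations have the same successor.
We design a test that finds which of the two lies on the accepting run.
The test cannot mark its starting point.
Instead it moves three heads that start around the merge, and we show that they always determine where they came from.

\myparagraph{Tours}
Consider a graph of out-degree at most one.
Split each vertex $c$ into two \emph{sides} $c\dn$ and $c\up$.
If $c$ has the predecessors $x_1,\dots,x_k$, in a fixed order, the \emph{tour} has the edges
\[
c\dn\to x_1\dn,\qquad x_j\up\to x_{j+1}\dn\quad(1\leq j<k),\qquad x_k\up\to c\up,
\]
or the single edge $c\dn\to c\up$ if $k=0$.
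If $c$ has no successor, we add $c\up\to c\dn$.
The tour of a tree is one cycle, its depth-first traversal.

In a configuration graph, the edges entering a configuration belong to one adjacent letter, and the edge leaving it belongs to the other.
So each edge of the tour belongs to a letter and is determined by it.
We omit the edges that would belong to letters beyond the endmarkers.
The tour is then the configuration graph of a reversible automaton with twice as many states.
Ignoring orientations, each letter gives a perfect matching of the sides at its two positions.

Fix a clean input accepted by $\T$, and let $K$ be the tree of configurations that reach $(L,q_F)$.
It is a connected component of the configuration graph.
It has exactly one configuration at each of the positions $0$, $L-1$ and $L$.
Its tour thus consists of two paths between positions $0$ and $L$, which we call the \emph{curves}.
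One is traversed before the initial configuration, and the other after it.

A \emph{cap} of $a_{i+1}$ is an edge of its matching with both ends at position $i$.
Checking the possible directions of $p$ and $q$ shows that each letter $[p\to q]$ or $[p\to\bot]$ has exactly one cap.

\myparagraph{Jumping over an arc}
Suppose that each letter gives a perfect matching on two copies of a set $X$, one at each of its positions.
The \emph{square} of this system is the following system of matchings on $X^2$.
If $x$ is matched with $x'$ at the same position, then $(x,y)$ is matched with $(x',y)$.
Otherwise, if $y$ is matched with $y'$ at the same position, then $(x,y)$ is matched with $(x,y')$.
Otherwise both coordinates cross the letter along their edges.

The \emph{left graph} at $i$ is formed by the letters $a_1,\dots,a_i$.
An \emph{arc} at $i$ is a component of it that is a path with both ends at position $i$.
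An arc does not visit position $0$.

\begin{lemma}\label{lem:square}
Let $x,x'$ be the ends of an arc at $i$, and let $y$ be at position $i$.
In the square, each of $(x,y)$ and $(y,x)$ is an end of an arc, and $(x,x)$ and $(x',x)$ are the two ends of an arc.
\end{lemma}

\begin{proof}
Along a path in the left graph of the square, each coordinate stays in its own component.
A path from $(x,y)$ or $(y,x)$ therefore avoids position $0$, and must end at position $i$.

Let $l$ be the leftmost position on the arc of $x$, and follow the path from $(x,x)$.
Whenever it uses the letter $a_l$, the first coordinate is matched at the same position, so the second one does not move.
The arc has an edge in $a_l$, which separates $x$ from $x'$.
Hence the second coordinate ends at $x$, and the other end of the path is $(x',x)$.
\end{proof}

Let $\{y,z\}$ be a cap of $a_{i+1}$ on one of the curves.
The components of $y$ and $z$ in the left graph are distinct, and at least one of them is an arc.
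By Lemma~\ref{lem:square}, the square has an arc from $(y,z)$ to some $(y',z')\neq(y,z)$.
Applying the lemma to the square, we get an arc from $(y,z,y,z)$ to $(y',z',y,z)$ in the square of the square.

The procedure \textsc{Jump} follows this last arc, using $O(n^4)$ states.
It stops when it is moving right and its last two coordinates form the cap of the next letter.
This cannot happen before the end of the arc, since these coordinates stay in distinct components of the left graph.
So \textsc{Jump} returns to position $i$.
It answers $w=y'$ if $y'\neq y$, and $w=z'$ otherwise.
The side $w$ is the other end of an arc starting at $y$ or $z$.

\myparagraph{The flow}
For a side $x$ of $K$ at a position $i<L$, we define a side $\varphi(x)$ at position $i+1$.
If $x$ is not on a cap of $a_{i+1}$, then $\varphi(x)$ is the side matched with $x$.
If $x$ is on the cap $\{y,z\}$, then $\varphi(x)=\varphi(w)$, where $w$ is the answer of \textsc{Jump}.
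Note that $x$ and $\varphi(x)$ lie on the same curve.
Let $I(x)$ consist of $x$ and the sides of $K$ that some iterate of $\varphi$ sends to $x$.
Distinct sides at the same position have disjoint sets $I(x)$.

\begin{lemma}\label{lem:flow}
Each $I(x)$ is a subpath of a curve.
\end{lemma}

\begin{proof}
We show by induction on $i$ that each component of a curve in the left graph at $i$ is partitioned into the subpaths $I(x)$, for its one or two ends $x$ at position $i$.
This is trivial for $i=0$.
Edges that cross the next letter extend these subpaths.
An edge with both ends at position $i+1$ creates a new component, made of two singletons.
Finally, consider the cap $\{y,z\}$, and say that $w$ and $y$ are the ends of the same arc.
Then $I(\varphi(w))$ consists of $\varphi(w)$, that whole arc, and $I(z)$.
These are consecutive on the curve.
\end{proof}

\myparagraph{Testing a merge}
Consider a merge where $c$ has the predecessors $x_1,x_2$.
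Its three \emph{corners} are the edges
\[
e_0=c\dn x_1\dn,\qquad e_1=x_1\up x_2\dn,\qquad e_2=x_2\up c\up .
\]
Two of $c,x_1,x_2$ lie at the same position, and their sides meet all three corners.
So we can fix an end $r_j$ of each $e_j$, all at one position.

The deterministic procedure $\Pp$ has a \emph{start node} attached to each merge.
From there it forms the triple $(r_0,r_1,r_2)$, and applies $\varphi$ to it as long as the three images are distinct.
When two images would coincide, it enters a \emph{halting node} attached to the current letter and labeled by the current triple.
The \emph{verdict} of this node is $1$ if the last two entries have the same image, and $2$ otherwise.

When exactly one entry is on a cap, $\Pp$ stores the other two and calls \textsc{Jump}.
It recovers the third from the last two coordinates of \textsc{Jump}.
Thus $\Pp$ has $O(n^6)$ states.
It needs no transitions out of positions $0$ and $L$, and we give it none.

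\begin{lemma}\label{lem:test}
Let $v$ be a merge of $K$.
Then $\Pp$ leads from $v$ to a halting node, and no other start node leads to that node.
If the accepting run passes through $x_b$, the verdict is $b$.
\end{lemma}

\begin{proof}
The tree $K$ has only two sides at position $L-1$, so $\Pp$ halts.
If the run passes through $x_1$, then $e_1$ and $e_2$ lie on one curve and $e_0$ on the other.
If it passes through $x_2$, then $e_0$ and $e_1$ lie on one curve and $e_2$ on the other.
Sides on different curves never have the same image, which gives the verdict.

Suppose that another merge $v'$ of $K$ leads to the same halting node, labeled $(w_0,w_1,w_2)$.
Then $I(w_j)$ contains both $r_j$ and the corresponding side $r_j'$ of $v'$.
The corners of $v$ cut the tour of $K$ into three parts: the subtree of $x_1$, the subtree of $x_2$, and the rest.
All the $r_j'$ lie in one part.
That part is bounded by two corners, and the ends of the third corner $e_j$ lie outside it.
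The subpath $I(w_j)$ joins $r_j$ to $r_j'$, so it contains a corner $e_k$ with $k\neq j$.
It then contains $r_k\in I(w_k)$, a contradiction.

Finally, start $\Pp$ at a merge outside $K$.
We claim that some entry of the triple always lies outside $K$, so that the halting node is different.
Moving along the tour never changes the component of a side.
A call of \textsc{Jump} for an entry in $K$ returns to the correct position.
A call for an entry outside $K$ may stop elsewhere, but it leaves that entry outside $K$.
\end{proof}

\myparagraph{The reversible transducer}
Take the oriented tour of the graph of $\Pp$.
Delete the edge $v\dn\to v\up$ at each start node $v$, and the edge $h\up\to h\dn$ at each halting node $h$.
This gives a reversible machine $\R$ with $O(n^6)$ states.
If $v$ is the only start node in the tree rooted at $h$, then $\R$ leads from $v\up$ to $h\up$.

\begin{proof}[Proof of Lemma~\ref{lem:elem}]
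Take $\T$, two copies $\R_1,\R_2$ of $\R$, and a copy $\overline{\R}$ with all edges reversed.
Remove the two edges $x_b\to c$ of each merge $v$, and add, for $b=1,2$:
\begin{itemize}
\item an edge from $x_b$ to $v\up$ in $\R_b$, with the output of the removed edge;
\item an edge from $h\up$ in $\R_b$ to $h\up$ in $\overline{\R}$, for each halting node $h$ with verdict $b$.
\end{itemize}
Also add an edge from $v\up$ in $\overline{\R}$ to $c$.
All in-degrees and out-degrees are now at most one.

On any input, a run that enters $\R_b$ at $v$ can only leave it for $\overline{\R}$, which retraces its steps to $v$ and continues to $c$.
So every accepting run of the new machine simulates the accepting run of $\T$, with the same output.
Conversely, if $\T$ accepts a clean input, Lemma~\ref{lem:test} shows that the new machine gets through every merge of the run.
\end{proof}

\section{The corridor construction}\label{sec:corridors}

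A \emph{layered graph} $G$ of width $n\geq 2$ has layers $V_0,\dots,V_L$ of $n$ vertices each.
Its $i$-th \emph{letter} is a set of directed edges among $V_{i-1}\cup V_i$, which may carry outputs.
For an interval $I=[l,r]$ with $l<r$, we write $G[I]$ for the graph formed by the letters $l+1,\dots,r$, and $\partial I$ for $V_l\cup V_r$.
A \emph{crossing} of $I$ is a walk of $G[I]$ from $V_l$ to $V_r$ (rightward) or from $V_r$ to $V_l$ (leftward).
If $I$ is divided into subintervals, a crossing of $I$ contains successive non-overlapping crossings of them, in the same direction.

\begin{lemma}\label{lem:path}
There is a deterministic two-way procedure with $O(n\log^2n)$ bits of memory for the following task.
It is given a layered graph of width $n$ whose last letter has no crossing, and two vertices of $V_0$.
It writes the output of a walk from the first vertex to the second if there is one, and rejects otherwise.
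\end{lemma}

We group the letters into nested blocks, on $3n$ levels, and answer reachability queries recursively.
A query may have to remember up to $n$ vertices on one level, which would lead back to a quadratic bound.
We therefore give each query a budget.
Remembering a vertex uses up one unit, and descending one level earns a constant number of units.
The work lies in showing that these budgets suffice, in particular for finding the blocks.

\myparagraph{Potentials}
A \emph{potential} on $I$ maps the vertices of $G[I]$ to a totally ordered set and does not decrease along edges.
A map on some of the vertices that does not decrease along walks extends to a potential with the same values: give each vertex the largest value that reaches it, or the least value if none does.

The level sets of a potential $f$ are its \emph{classes}.
The \emph{type} of a class is the set of directions in which it contains a crossing of $I$.
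Its \emph{weight} is $0$, $2$ or $3$, according as its type has zero, one or two directions.
Let $\wt_I(f)$ be the total weight of the classes, and let $\mu(I)$ be the maximum of $\wt_I(f)$ over all potentials.
Then $\mu(I)\leq3n$, and neither quantity decreases when we pass to a subinterval.

A potential is \emph{reduced} if all its classes have positive weight.
It then has at most $n$ classes, so a crossing of $n$ letters crosses one of them inside a single class.
A potential of positive weight can be made reduced, without loss of weight, by merging classes of weight zero with their neighbors in the order.

\begin{lemma}\label{lem:tight}
Let $g$ be a potential on $I$, and let $b$ be a subinterval with $\mu(b)\leq\wt_I(g)$.
Then each class has the same type on $b$ as on $I$.
If two crossings of $b$ lie in the same class, the start of either one reaches the end of the other in $G[b]$.
\end{lemma}

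\begin{proof}
Types can only grow on $b$, and the total weight cannot.
Suppose that the start of a crossing $\pi$ does not reach the end of a crossing $\pi'$ in the same class.
Split this class in two, placing on top the vertices reachable in $G[b]$ from the start of $\pi$.
The result is a potential on $b$ in which $\pi$ and $\pi'$ lie in different classes.
These weigh at least $4$ together, whereas the old class weighed at most $3$.
This contradicts $\mu(b)\leq\wt_I(g)$.
\end{proof}

\myparagraph{Levels}
For $m=3n,\dots,0$, we divide $[0,L]$ into \emph{$m$-blocks} $B$ with $\mu(B)\leq m$.
For each of them we define preorders $E_0(B)\subseteq E_1(B)\subseteq\cdots$ on $\partial B$, all contained in the reachability relation of $G[B]$.
The index is the \emph{budget}.
When the level is clear, $\Gamma_d$ denotes the layered graph whose letters are the relations $E_d(B)$.
We maintain two invariants, for all $d\geq0$ and all $m$-blocks $B$.
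\begin{description}
\item[(I1)] Let $f$ be a potential of $G[B]$ of weight at least $m-d$. If a walk inside one class leads from $x\in\partial B$ to $y\in\partial B$, then $(x,y)\in E_d(B)$.
\item[(I2)] Every potential of $\Gamma_d[B]$ whose weight in $\Gamma_d$ is at least $m-d$ extends to a potential of $G[B]$.
\end{description}
The $3n$-blocks are the letters, and on them every $E_d$ is reachability.
Both invariants are then trivial.
We now pass from a level $m\geq1$ to level $m-1$.

\myparagraph{Corridors}
A \emph{corridor} is a union $C$ of consecutive $m$-blocks, with the following data.
\begin{itemize}
\item Block boundaries $t_{-2}<t_{-1}<\dots<t_{p+2}$, with $p\geq1$ and $C=[t_{-2},t_{p+2}]$. They divide $C$ into \emph{segments}, each made of at least $2n^2$ and at most $O(n^3)$ blocks.
\item A reduced potential $g$ of $G[C]$ of weight $m$, with classes $1,2,\dots$
\item For each class $k$ and each $a$, a \emph{hub} $h_k(a)$ in class $k$ and layer $t_a$.
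\item For $-1\leq a\leq p$ and each direction in the type of $k$, a \emph{link}. This is a walk of $\Gamma_0$ between $h_k(a)$ and $h_k(a+1)$, in that direction, that stays in $[t_{a-1},t_{a+2}]$.
\end{itemize}
The hubs and links of class $k$ form the \emph{core} $k$, which has the type and weight of the class.
The \emph{interior} of the corridor is $J=[t_0,t_p]$.
The segments $[t_{-1},t_0]$ and $[t_p,t_{p+1}]$ are its \emph{margins}.

\begin{lemma}\label{lem:structure}
The $m$-blocks can be grouped into $(m-1)$-blocks $B$ with $\mu(B)\leq m-1$, such that each $B$ contains $O(n^2)$ disjoint corridors and only $n^{O(1)}$ $m$-blocks outside their interiors.

Moreover, consider a machine that can move from one $m$-block to the next, in both directions, and query $E_0$.
With $O(\log^2n)$ further bits, including two counters that it updates as it moves, it can recognize the boundaries of the $(m-1)$-blocks and of the interiors.
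It can also find the layers $t_a$, the hubs and their types, and pass from a hub to the adjacent hubs of its core.
\end{lemma}

The proof is in Appendix~\ref{app:structure}.

\myparagraph{Routes}
In a corridor, the \emph{marked} vertices are the vertices of $\partial J$ and the hubs $h_k(a)$ with $0\leq a\leq p$.
An \emph{$e$-step} is a possibly empty walk of $\Gamma_e[C]$ between marked vertices that stays within $n+10$ segments of its starting layer.
A \emph{ride} is a possibly empty sequence of links between marked hubs, along one core and in one direction of its type.

A \emph{$d$-route} leads from a vertex of $\partial J$ to a vertex of $\partial J$.
For some $s\leq d+14$, it consists of $s+1$ steps alternating with $s$ rides, and all its steps are $(d+14-s)$-steps.
Thus each ride costs one unit of budget.

Let $B$ be an $(m-1)$-block, and call an $m$-block of $B$ \emph{outer} if it lies in no interior.
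Let $\Sigma_d$ be the layered graph with one letter for each outer block $b$, namely $E_{d+14}(b)$, and one letter for each interior, whose edges are its $d$-routes.
It has $n^{O(1)}$ vertices.
We define $E_d(B)$ as reachability in $\Sigma_d$ between vertices of $\partial B$.
These relations grow with $d$ and are contained in the reachability relation of $G[B]$.

\begin{lemma}\label{lem:invariants}
Invariants \textup{(I1)} and \textup{(I2)} hold on level $m-1$.
\end{lemma}

The proof is in Appendix~\ref{app:correct}.

\begin{proof}[Proof of Lemma~\ref{lem:path}]
The first $0$-block $B$ has no crossing, so a walk that starts in $V_0$ stays in $G[B]$.
By (I1) for the constant potential, $E_0(B)$ is exactly reachability on $\partial B$.
It remains to implement three procedures on each level:
\begin{itemize}
\item \textsc{Move} goes to the next or previous block boundary;
\item \textsc{Test}$(d,x,y)$ decides whether $(x,y)\in E_d(B)$ for the current block $B$;
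\item \textsc{Write}$(d,x,y)$ writes, for such a pair, the output of a walk from $x$ to $y$.
\end{itemize}
The last two return to the position where they started.
On level $3n$, all three are read off the current letter.
On level $m-1$ they call those of level $m$, and \textsc{Move} is given by Lemma~\ref{lem:structure}.

For \textsc{Test} and \textsc{Write}, we apply Savitch's algorithm to $\Sigma_d$.
A layer of $\Sigma_d$ is named by its rank, and is found by scanning $B$ from its left end.
An edge in an outer block is handled by a call with budget $d+14$.

To look for a $d$-route from $x$ to $y$, we enumerate \emph{patterns}.
A pattern specifies $s$, the core and direction of each ride, and the displacement of each step, measured in segments.
It takes $O((s+1)\log n)$ bits.
A core is named by its nearest hub, and these names are updated as the head moves.
Whether a prescribed step is available at the current layer is a reachability question in a window of $n^{O(1)}$ blocks of $\Gamma_{d+14-s}$.

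For a fixed pattern, a greedy search is exact.
During each ride, we choose among the layers where the next step is available.
We take the one from which that step lands earliest in the direction of the following ride, since every later landing point can then be reached by riding.
The chosen layer is either the first or the last available one on the current ride.
To decide whether an available layer is the last, we scan ahead to another one or to the end of $J$, and then return to the nearest available layer behind.
The last step has to end in $y$, which fixes where it starts.
No position needs to be stored.
Once a pattern succeeds, \textsc{Write} repeats the search and expands each step and link in order, using Savitch's algorithm and \textsc{Write} on level $m$.

Let $M(m,d)$ bound the memory needed on level $m$ with budgets at most $d$, including the counters of all finer levels.
The calls made for Lemma~\ref{lem:structure} and for links have budget $0$.
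So, for a constant $c$, we have $M(3n,d)\leq c\log n$ and
\[
M(m-1,d)\leq c\log^2n+\max_{0\leq s\leq d+14}\bigl(cs\log n+M(m,d+14-s)\bigr).
\]
Here all budgets are at most $42n$, since we start with budget $0$ on level $0$.
By induction,
\[
M(m,d)\leq c\,(3n-m+1)(\log^2n+14\log n)+cd\log n .
\]
In particular $M(0,0)=O(n\log^2n)$.
\end{proof}

\section{Conclusion}\label{sec:concl}

Determinism and reversibility are polynomially equivalent for two-way transducers, so a cascade of a fixed number of deterministic machines collapses into one at polynomial cost.
We have not tried to optimize the exponent $6$.

For uniformization, and for determinizing two-way automata, the logarithm of the number of states needed lies between $\Omega(n)$ and $O(n\log^2n)$.
Whether $2^{O(n)}$ states suffice remains open.
In our construction, the budgets account for only $O(n\log n)$ bits.
The remaining factor comes from running reachability and determinant computations separately on each level.

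\begin{thebibliography}{99}
\bibitem{Ben73} C.~H. Bennett. Logical reversibility of computation. \emph{IBM J. Res. Dev.} 17:525--532, 1973.
\bibitem{Ber84} S.~J. Berkowitz. On computing the determinant in small parallel time using a small number of processors. \emph{Inf. Process. Lett.} 18:147--150, 1984.
\bibitem{Bor77} A.~Borodin. On relating time and space to size and depth. \emph{SIAM J. Comput.} 6:733--744, 1977.
\bibitem{DFJL17} L.~Dartois, P.~Fournier, I.~Jecker and N.~Lhote. On reversible transducers. \emph{ICALP 2017}, LIPIcs 80, 113:1--113:12. arXiv:1702.07157.
\bibitem{DGGGK24} L.~Dartois, P.~Gastin, L.~Germerie Guizouarn, R.~Govind and S.~Krishna. Reversible transducers over infinite words. \emph{CONCUR 2024}. arXiv:2406.11488.
\bibitem{DGGK22} L.~Dartois, P.~Gastin, R.~Govind and S.~Krishna. Efficient construction of reversible transducers from regular transducer expressions. \emph{LICS 2022}. arXiv:2202.04340.
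\bibitem{EH01} J.~Engelfriet and H.~J. Hoogeboom. MSO definable string transductions and two-way finite-state transducers. \emph{ACM Trans. Comput. Log.} 2:216--254, 2001.
\bibitem{HU67} J.~E. Hopcroft and J.~D. Ullman. An approach to a unified theory of automata. \emph{Bell Syst. Tech. J.} 46:1793--1829, 1967.
\bibitem{Kap06} C.~Kapoutsis. \emph{Algorithms and Lower Bounds in Finite Automata Size Complexity}. PhD thesis, MIT, 2006.
\bibitem{KO13} M.~Kunc and A.~Okhotin. Reversibility of computations in graph-walking automata. \emph{MFCS 2013}.
\bibitem{LMT00} K.-J. Lange, P.~McKenzie and A.~Tapp. Reversible space equals deterministic space. \emph{J. Comput. Syst. Sci.} 60:354--367, 2000.
\bibitem{OAI26} OpenAI. An exponential two-way deterministic state lower bound for one-way liveness. Preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem{SS78} W.~J. Sakoda and M.~Sipser. Nondeterminism and the size of two way finite automata. \emph{STOC 1978}.
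\bibitem{Sav70} W.~J. Savitch. Relationships between nondeterministic and deterministic tape complexities. \emph{J. Comput. Syst. Sci.} 4:177--192, 1970.
\bibitem{She59} J.~C. Shepherdson. The reduction of two-way automata to one-way automata. \emph{IBM J. Res. Dev.} 3:198--200, 1959.
\bibitem{Sim90} I.~Simon. Factorization forests of finite height. \emph{Theor. Comput. Sci.} 72:65--94, 1990.
\bibitem{Sip80} M.~Sipser. Halting space-bounded computations. \emph{Theor. Comput. Sci.} 10:335--338, 1980.
\bibitem{dS13} R.~de Souza. Uniformisation of two-way transducers. \emph{LATA 2013}.
\bibitem{Var89} M.~Y. Vardi. A note on the reduction of two-way automata to one-way automata. \emph{Inf. Process. Lett.} 30:261--264, 1989.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:structure}}\label{app:structure}

We work in $\Gamma=\Gamma_0$, whose letters are the $m$-blocks, and write $\mu_\Gamma$ for $\mu$ computed in $\Gamma$.
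Let $I$ be a union of consecutive $m$-blocks.
By (I2), applied block by block, a potential of $\Gamma[I]$ of weight at least $m$ extends to $G[I]$.
Hence $\mu_\Gamma(I)\leq m$, and Lemma~\ref{lem:tight} applies in $\Gamma$ to every potential of weight $m$.
By (I1), $\mu(I)=m$ implies $\mu_\Gamma(I)=m$.

\myparagraph{Hubs}
Cut $\Gamma$ into \emph{chunks} $W_1,W_2,\dots$ of $N=2n^2+(8n^2+1)n$ letters, the last chunk being possibly shorter.
A full chunk $W$ consists of $2n^2$ letters followed by $8n^2+1$ \emph{zones} of $n$ letters each.

The \emph{signature} of a vertex $v$ of $\Gamma[W]$ is a pair of subsets of $\partial W$: the vertices that reach $v$, and those that $v$ reaches, within $\Gamma[W]$.
Along a walk the first set grows and the second shrinks, so the signature changes at most $4n$ times.
A signature is \emph{persistent} in a zone if it is constant along some crossing of that zone.
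Its type is the set of directions of such crossings, and its weight is $2$ or $3$ as before.

Suppose that in some zone the persistent signatures have total weight exactly $m$, and take the first such zone.
Its left layer is the \emph{hub layer} of $W$.
For each persistent signature, the least vertex of this layer with that signature is a \emph{hub}, of the same type.
If there is no such zone, or if the chunk is not full, it has no hubs.

\begin{claim}\label{cl:hubs}
Let $g$ be a reduced potential of weight $m$ on a full chunk $W$.
Then $W$ has exactly one hub in each class, and it has the type of that class.
For every crossing $\pi$ of $W$ in this class, the start of $\pi$ reaches the hub, and the hub reaches the end of $\pi$.
\end{claim}

\begin{proof}
Let $\tau$ cross a zone with constant signature $\sigma$.
It crosses some letter inside a class $k$.
Let $\pi$ be any crossing of $W$ in class $k$.
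By Lemma~\ref{lem:tight}, the start of $\pi$ reaches $\tau$, and $\tau$ reaches the end of $\pi$.
The same then holds for every vertex with signature $\sigma$, and all these vertices lie in class $k$.
In particular $\tau$ lies in class $k$, and its direction belongs to the type of $k$.

If two such crossings of a zone lie in the same class, the start of each reaches the end of the other, so their signatures are equal.
The persistent signatures of any zone therefore inject into the classes, with their types included in those of the classes.
If their total weight is $m$, this injection is a bijection that preserves types.

It remains to find a zone of weight $m$.
Choose a crossing of $W$ for each class and each direction in its type.
These at most $2n$ walks change signature at most $8n^2$ times in total.
So they all cross some zone with constant signatures, and that zone has weight $m$.
\end{proof}

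\myparagraph{Links}
Suppose that $W_a$ and $W_{a+1}$ have equally many hubs, and at least one.
Form a matrix whose rows and columns are their hubs.
An entry is $1$ if the two hubs have the same type and are joined in $\Gamma[W_a\cup W_{a+1}]$ by a walk in each direction of this type.
Otherwise it is $0$.
Select the entries that equal $1$ and have an odd cofactor.
If they form a bijection between the hubs, we say that the chunks are \emph{linked}, and the walks joining the selected pairs are the links.

Suppose that both chunks are full and that $g$ is a reduced potential of weight $m$ on $W_a\cup W_{a+1}$.
By Claim~\ref{cl:hubs}, the two hubs of each class give an entry $1$: use a crossing of $W_a\cup W_{a+1}$ in that class.
For each type, the corresponding submatrix is triangular in the order of the classes.
So the matrix has a unique perfect matching.
The cofactor of a nonzero entry counts, modulo $2$, the perfect matchings through that entry.
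Hence the chunks are linked, and the links respect the classes of $g$.

\myparagraph{Breaks}
An index $a$ is \emph{good} if $W_a$ is linked to both $W_{a-1}$ and $W_{a+1}$.
The first and last indices are not good.
Along consecutive good indices, the links join the hubs into cores.
A \emph{hop} at a good index $a$ is a pair $(k,k')$ of distinct cores such that a hub of $k$ reaches a hub of $k'$ within $U_a=W_{a-1}\cup W_a\cup W_{a+1}$.

For a hop $e$ at $a$, let $a'<a$ be the last index that is not good or has the hop $e$.
We say that $e$ \emph{closes a cycle} if it lies on a directed cycle of hops that occur at indices in $(a',a]$.
An index is a \emph{break} if it is not good, or if one of its hops closes a cycle.

\begin{claim}\label{cl:drop}
If a union $I$ of consecutive full chunks contains $n^2+3$ breaks, then $\mu(I)<m$.
\end{claim}

\begin{proof}
Otherwise $\Gamma[I]$ has a reduced potential of weight $m$.
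All indices of $I$ except possibly the first and last are then good, the cores follow the classes, and each hop at these indices increases the potential strictly.
There are at least $n^2+1$ breaks among these indices, so two of them are caused by the same hop.
The cycle closed at the later one uses only indices after the earlier one.
This is impossible, as the potential would increase along the whole cycle.
\end{proof}

Write $t_a$ for the hub layer of $W_a$.

\begin{claim}\label{cl:corridor}
Suppose that $a_0<a_1$ and that none of $a_0,\dots,a_1$ is a break.
Then $\Gamma[t_{a_0},t_{a_1}]$ has a reduced potential of weight $m$ with one core in each class, of the same type.
\end{claim}

\begin{proof}
The hops at these indices form an acyclic graph.
Indeed, consider the first index $a$ at which a cycle appears.
That cycle contains a hop that occurs at $a$ but not in $[a_0,a)$, and this hop makes $a$ a break.
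Number the cores in a topological order.

For $a_0\leq a<a_1$, the numbering of the hubs in $U_a$ extends to a potential $g_a$ on $U_a$.
The links show that $g_a$ is reduced and has weight $m$ on the segment $[t_a,t_{a+1}]$.
Call a \emph{touch} any crossing of a letter of this segment inside a class $k$ of $g_a$.
Every crossing of the segment contains a touch.
By Lemma~\ref{lem:tight}, a hub of core $k$ reaches the end of the touch, and the start of the touch reaches a hub of core $k$, both within $W_a\cup W_{a+1}$.

Now take a walk between two hubs in $W_{a_0}\cup\dots\cup W_{a_1}$, and a maximal family of non-overlapping touches along it.
Each piece that remains crosses no segment, so it meets at most one hub layer.
It therefore lies strictly between $t_{a-1}$ and $t_{a+1}$ for some $a\in[a_0,a_1]$.
Extend it to hubs on both sides, using the adjacent touches.
The extended piece lies in $U_a$, so it either joins a core to itself or gives a hop.
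Thus the numbering does not decrease along the whole walk.

The numbering consequently extends to a potential on $W_{a_0}\cup\dots\cup W_{a_1}$.
Its weight on $[t_{a_0},t_{a_1}]$ is at least $m$ because of the links, and it cannot be larger.
\end{proof}

\myparagraph{The blocks}
End an $(m-1)$-block after every $(n^2+3)$-th break, and at the end of the input.
The last block contains the last letter of $G$, so it has $\mu=0$.
The other blocks have $\mu\leq m-1$ by Claim~\ref{cl:drop}.

Each maximal sequence $a_0,\dots,a_1$ of non-breaks lies in one block.
If $a_1-a_0\geq5$, we declare $C=[t_{a_0},t_{a_1}]$ a corridor, and renumber its hub layers from $-2$.
Its potential is given by Claim~\ref{cl:corridor} and (I2).
Its segments have between $2n^2$ and $2N$ letters, and its links stay in the required intervals.
A block contains at most $n^2+3$ breaks and at most as many maximal sequences of non-breaks.
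Each sequence leaves at most $6N$ letters outside the interiors.
This proves the first part of the lemma.

\myparagraph{The machine}
The two counters hold the position in the current chunk and the number of breaks passed, modulo $n^2+3$.
Signatures, hubs, links and hops depend on a bounded number of chunks.
They are obtained by a bounded nesting of reachability and determinant computations on data of size $n^{O(1)}$.
This takes $O(\log^2n)$ bits, including an offset that lets the head return.

To decide whether a hop $e$ at $a$ closes a cycle, run Savitch's algorithm on the cores, named by their hubs in $W_a$.
To test whether a given pair is a hop in $(a',a]$, walk left until $a'$, carrying the hubs of this pair and those of $e$.
Then walk right until the first index that has the hop $e$, which is $a$.
So breaks can be recognized with $O(\log^2n)$ bits, and the head returns to its place.
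The counter of breaks is left unchanged during this test.
Finally, the boundaries of the interiors are determined by the breaks within a bounded number of chunks.
\qed

\section{Correctness of the construction}\label{app:correct}

We prove Lemma~\ref{lem:invariants}.
Fix an $(m-1)$-block $B$ and a budget $d$, and call the vertices of $\Sigma_d$ \emph{anchors}.
Fix also a corridor $C$ of $B$, with interior $J$ and potential $g$.
The \emph{end hubs} of core $k$ are $h_k(0)$ and $h_k(p)$.
We use two facts.
\begin{description}
\item[(F1)] A walk of $G[C]$ inside a class of $g$, between boundary vertices of $m$-blocks, gives a walk of $\Gamma_0$ over the same blocks. This is (I1) on level $m$.
\item[(F2)] Let $-1\leq a\leq p$, and let $\tau$ cross a block of $[t_a,t_{a+1}]$ inside class $k$. Let $\lambda$ be a link of core $k$ over this segment. Then the start of $\lambda$ reaches the end of $\tau$, and the start of $\tau$ reaches the end of $\lambda$, inside class $k$ and within $[t_{a-1},t_{a+2}]$. This follows from Lemma~\ref{lem:tight}, since $\lambda$ crosses the same block.
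\end{description}

The first lemma shows that a map of large weight leaves most cores on one side of any threshold.

\begin{lemma}\label{lem:count}
Let $f$ map the anchors to integers, and suppose that it does not decrease along $d$-routes, nor along walks of $G$ inside outer blocks.
Say that a value $\beta$ is \emph{witnessed} in a direction if each margin has a crossing in that direction all of whose anchors have value $\beta$.
Give $\beta$ weight $0$, $2$ or $3$ accordingly.
For any real $\theta$, consider the cores whose end hubs have values both above $\theta$ or both below $\theta$.
Their total weight is at least that of the values $\beta\neq\theta$.
\end{lemma}

\begin{proof}
The map $f$ does not decrease along a ride from one end hub to the other, since this is a route.
Nor does it decrease along the walks that (F2) provides for a margin.
Indeed, by (F1), these split into walks in outer blocks and $0$-steps between vertices of $\partial J$.

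Choose one crossing of each margin for each witnessed value and direction.
There are at most $2n$ of them per margin, and $g$ increases at most $n-1$ times along each.
A margin has at least $2n^2$ blocks.
So it has a block that each of these walks crosses inside a single class of $g$.
Fix such a block in each margin.

Let $\beta>\theta$ be witnessed in some direction.
Take the fixed block of the margin that comes first in this direction, and let $k$ be the class in which the witness crosses it.
The type of $k$ contains the direction.
By (F2), the start of this crossing reaches the nearer end hub of $k$, from which a ride leads to the other.
So both end hubs have values at least $\beta$.
For $\beta<\theta$, use the margin that comes last.
Symmetrically, we get a core whose end hubs have values at most $\beta$.
In both cases, assign this core to $\beta$ and the direction.

Suppose that $\beta$ and $\beta'$ are assigned the same core.
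They lie on the same side of $\theta$.
If they use the same direction, they use the same block, and Lemma~\ref{lem:tight} gives $\beta=\beta'$.
Otherwise the core has both directions, and its end hubs have equal values.
By (F2) for both links over a margin, this common value equals both $\beta$ and $\beta'$.
So distinct values receive distinct cores.
A value witnessed in both directions receives either a core of weight $3$ or two cores, which proves the bound.
\end{proof}

The second lemma shows that routes detect every walk that leaves a set, provided that few cores enter or leave it.

\begin{lemma}\label{lem:closed}
Let $S\subseteq\partial J$ be closed under $d$-routes.
Let $Z$ be the set of cores with exactly one end hub in $S$, and suppose that $Z$ has total weight at most $d+4$.
Then no walk of $G[J]$ leads from $S$ to $\partial J\setminus S$.
\end{lemma}

\begin{proof}
For $i\leq j$, let $e(i,j)$ be $6$ plus the total weight of the cores $k\in Z$ with $i<k<j$.
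A \emph{tight sequence} starts in $S$ with a step, alternates steps and rides, and satisfies two conditions:
\begin{itemize}
\item its rides use cores $k_1<\dots<k_s$, and $k_2,\dots,k_{s-1}$ belong to $Z$;
\item each of its steps from a class $i$ to a class $j$ is an $e(i,j)$-step.
\end{itemize}
No $k_r$ lies strictly between the two classes of a step, so every step satisfies
\[
e(i,j)\leq 6+(d+4)-2\max(s-2,0)\leq d+14-s .
\]
A tight sequence that ends in $\partial J$ is therefore a $d$-route, after adding an empty step if needed.
Hence it ends in $S$.

Let $\widehat S$ consist of $S$ and the ends of the tight sequences that end with a ride.
Then $\widehat S\cap\partial J=S$, and $\widehat S$ is closed under rides.
So along each core, membership in $\widehat S$ changes in at most one segment.
A core outside $Z$ has either none of its marked hubs in $\widehat S$, or all of them.
In the latter case, each of them is reached by a tight sequence with a single ride.

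It follows that $\widehat S$ is closed under $e(i,j)$-steps from class $i$ to class $j$.
Indeed, a step that starts in $S$ begins a new tight sequence.
A step that starts at a hub of $\widehat S$ can be appended to a tight sequence whose last ride is on a core of $Z$ or is its only ride.
In both cases we add an empty ride if the step ends at a hub.
The one exception is a step between two hubs of the same core.
By Lemma~\ref{lem:tight}, such a step cannot go against the type of the core, so a ride can replace it.

Let $H$ consist of $G[J]$ and all edges of $G[C]$ that lie inside a class of $g$.
Call a walk of $H$ \emph{bad} if it leads from $\widehat S$ to a marked vertex outside $\widehat S$.
It suffices to show that there is no bad walk.
Otherwise, choose one that ends in the least possible class $j$ and, subject to this, starts in the greatest possible class $i$.

\emph{Making the walk short.}
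Call a segment of $J$ \emph{calm} if no core changes membership in $\widehat S$ in it.
At most $n$ segments of $J$ are not calm.
Take a maximal family of non-overlapping subwalks that each cross a block of a calm segment inside one class.
Color such a subwalk black if the two hubs of its class that bound its segment are in $\widehat S$, and white otherwise.
Color the start of the walk black and its end white.

Some black item is directly followed by a white one.
The piece between them crosses no calm segment, so it crosses at most $n+4$ segments of $C$.
By (F2), we can extend it backward to a vertex of $\widehat S$ and forward to a marked vertex outside $\widehat S$.
This gives a bad walk $\pi$ that lies within $n+10$ consecutive segments.
It starts in a class at least $i$ and ends in a class at most $j$.
By the choice of $i$ and $j$, both are equalities.

\emph{Bounding its budget.}
Let $T_1$ consist of the vertices with $g>j$, together with those reachable in $H$ from a vertex of $\widehat S$ with $g>i$.
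Let $T_2$ consist of $T_1$ and the vertices reachable in $H$ from the start of $\pi$.
Both sets are closed in $H$.
By the maximality of $i$, the walk $\pi$ lies in $T_2\setminus T_1$.
Define a potential of $H$, ordered lexicographically, by
\[
g'(v)=\begin{cases}
(0,g(v))&\text{if }v\notin T_2,\\
(1,0)&\text{if }v\in T_2\setminus T_1,\\
(2,g(v))&\text{if }v\in T_1.
\end{cases}
\]
Consider the links of a core $k$ over the segments of $J$.
If $k<i$, they avoid $T_2$.
If $k>j$, they lie in $T_1$.
Now let $i<k<j$ and $k\notin Z$.
If the marked hubs of $k$ are in $\widehat S$, its links lie in $T_1$.
Otherwise they avoid $T_2$, since a link meeting $T_2$ would give a bad walk ending in class $k<j$.

Each of these cores thus lies in its own class of $g'$.
The remaining cores weigh at most $e(i,j)$ in total.
So $g'$ has weight at least $m-e(i,j)$ on every $m$-block of $J$.
The walk $\pi$ lies in one class of $g'$.
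By (I1), its pieces in the blocks of $J$ give edges of $\Gamma_{e(i,j)}$.
By (F1), its other pieces give edges of $\Gamma_0$.
Hence $\pi$ gives an $e(i,j)$-step that leaves $\widehat S$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:invariants}]
For (I1), let $f$ be an integer potential of $G[B]$ of weight at least $m-1-d$.
Take a walk between vertices of $\partial B$ inside the class $\theta$, and split it at the anchors.
By (I1) on level $m$, a piece in an outer block $b$ gives a pair of $E_{d+1}(b)$, hence an edge of $\Sigma_d$.

Consider a piece from $x$ to $y$ in an interior $J$.
Let $S$ consist of the vertices of $\partial J$ with $f>\theta$, together with those reachable from $x$ by a sequence of $d$-routes.
This set is closed under $d$-routes, and $f\geq\theta$ on it.
The classes other than $\theta$ weigh at least $m-d-4$.
By Lemma~\ref{lem:count}, the cores with exactly one end hub in $S$ weigh at most $d+4$.
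By Lemma~\ref{lem:closed}, we have $y\in S$.
Since $f(y)=\theta$, the vertex $y$ is reachable from $x$ in $\Sigma_d$.
This proves (I1).

For (I2), let $f$ be an integer potential of the relation $E_d(B)$, of weight at least $m-1-d$.
Extend it to a potential of $\Sigma_d$, which has the same weight.
On an outer block $b$, it is a potential of $E_{d+14}(b)$ of weight at least $m-1-d$.
By (I2) on level $m$, it does not decrease along walks of $G[b]$.
Its crossings of $\Sigma_d$ contain crossings of the margins, so its classes are witnessed in the sense of Lemma~\ref{lem:count}.

Now take an interior $J$ and a half-integer $\theta$.
The set $S=\{v\in\partial J: f(v)>\theta\}$ is closed under $d$-routes.
By Lemma~\ref{lem:count}, the cores with exactly one end hub in $S$ weigh at most $d+1$.
By Lemma~\ref{lem:closed}, no walk of $G[J]$ leads from $S$ to $\partial J\setminus S$.
As $\theta$ and $J$ are arbitrary, $f$ does not decrease along any walk of $G[B]$ between anchors.
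It therefore extends to a potential of $G[B]$.
\end{proof}

\end{document}
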